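\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\date{}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\FC}{\mathcal{F}C_b^{\infty}}
\newcommand{\Cpol}{C^1_{\rm pol}}
\newcommand{\Dom}{{\rm Dom}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\vspace*{0.2cm}

\centerline{\Large\bf On the uniqueness of the Dirichlet form}

\vskip .1in

\centerline{\Large\bf for the stochastic quantization equation}

\vskip .1in

\centerline{\Large\bf in dimension three}

\vskip 0.3in

{\it We prove that smooth cylinder functions are dense in the Dirichlet space of
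the dynamical $\Phi^4_3$ model on the torus. Hence the pathwise construction and
the Dirichlet form construction of this model give the same process, which
answers a question of R.~Zhu and X.~Zhu.}

\vskip 0.3in
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{\sc Introduction}

The object of this paper is the stochastic quantization equation
\begin{equation}\label{e1}
\partial_t\Phi=(\Delta-1)\Phi-\Phi^3+(m+\infty)\Phi+\xi, \quad \Phi|_{t=0}=x,
\end{equation}
on the torus $\mathbb{T}^3$, known as the dynamical $\Phi^4_3$ model. Here $\xi$ is
space-time white noise, $m$ is a real number and $\infty$ stands for
renormalization.

Such equations were proposed by Parisi and Wu \cite{PW}, and there are two ways
of giving them a meaning. The first starts from the Euclidean field measure $\mu$
and takes the diffusion associated with the closure of the form
\begin{equation}\label{form}
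\frac12\int\langle Df, DG\rangle_{L^2}\,d\mu
\end{equation}
defined on cylinder functions. The second solves the equation pathwise. In
dimension two they were carried out in \cite{AR} and \cite{DD}, respectively,
and R\"ockner, Zhu and Zhu \cite{RZZ} showed that they lead to the same process.
Essential self-adjointness for regularized two-dimensional equations was proved
in \cite{LR, DT}. Maximal dissipativity for the quartic model on the plane has
recently been obtained by Nagoji \cite{N}.

In dimension three, local pathwise solutions were constructed by Hairer \cite{H}
and by Catellier and Chouk \cite{CC}, and Mourrat and Weber \cite{MW} proved that
they are global. For the invariance of the $\Phi^4_3$ measure see \cite{HMk, ZZ}.
Even the closability of (\ref{form}) was unknown for a long time (see
\cite{AMR}). It was established by Zhu and Zhu \cite{ZZ}, who proved that the
Dirichlet form of the pathwise solution is an \emph{extension} of (\ref{form}).
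The closure of (\ref{form}) therefore defines a second diffusion with the same
reversible measure. They asked whether the two processes coincide, that is,
whether cylinder functions are dense in the Dirichlet space of the first one.
To our knowledge, this question has remained open.

The two-dimensional arguments use the logarithmic derivatives of $\mu$, which
make the generator explicit on cylinder functions. In dimension three $\mu$ is
singular with respect to the free field \cite{BG}, and the formal logarithmic
derivative contains a renormalized cube which is not available at a fixed time.
The strong Feller property is known \cite{HM}, but it does not decide a question
of this kind, as Example \ref{ex} shows.

We answer the question in the affirmative (Theorem \ref{th-core}). The main step
is the following Lipschitz estimate for the transition probabilities
(Theorem \ref{th-lip}):
$$
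\|P_t(x,\,\cdot\,)-P_t(y,\,\cdot\,)\|_{TV}\le
C\bigl(1+t^{-1}+\|x\|_{B^{-3/5}_{\infty,\infty}}+\|y\|_{B^{-3/5}_{\infty,\infty}}\bigr)^q\,
\|x-y\|_{B^{-3/5}_{2,\infty}}.
$$
It matters that the last norm is weaker than the norm of $L^2$ and is finite
$\mu$-almost everywhere. We also show that the Dirichlet operator of $\mu$, on a
domain of continuously differentiable functions defined in terms of $\mu$ alone,
is essentially self-adjoint and $L^p$-unique, and that the Cauchy problem for
its Fokker--Planck--Kolmogorov equation is well posed (Theorem \ref{th-op}).

The plan of the proof loosely resembles the work of Manita and Shaposhnikov \cite{MS}
on Fokker--Planck--Kolmogorov equations in domains of $\mathbb{R}^d$. They exhaust
the domain by sets on which the coefficients are under control, allow at first a
loss of mass, and only afterwards account for this loss by a Lyapunov function.
For uniqueness they test the equation against solutions of the adjoint problem.
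Here the state space is exhausted by balls, and the equation is stopped when the
noise becomes large. Two stopped solutions can be made to meet outside an event
of small probability. Discarding this event would give only a H\"older estimate.
Instead, we pass the missing mass to a larger ball and start again. A power of
the radius is a Lyapunov function for this iteration. The resulting estimate
makes the solutions $P_tF$ of the adjoint problem admissible as test functions.

Several ideas are borrowed. The change of variables in Lemma \ref{lem-jp}
is due to Jagannath and Perkowski \cite{JP}. Coupling by change of measure goes
back to \cite{ATW}, and Bailleul \cite{Ba} applied it to the $\Phi^4_3$ model to
prove uniqueness of the invariant measure and a Harnack type inequality. Shifts of
the noise also underlie \cite{HM}. Kunick and Tsatsoulis \cite{KT} restarted the
two-dimensional equation at stopping times in order to obtain gradient estimates.

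Let us fix the notation and state the known results on which we rely.

Throughout, $z=3/5$, $\kappa=1/100$, $A=\Delta-1$, $\LL=\partial_t-A$, and
$H=L^2(\mathbb{T}^3)$ with inner product $\langle\,\cdot\,,\,\cdot\,\rangle$.
The norm of the Besov space $B^{\alpha}_{p,\infty}(\mathbb{T}^3)$, built on
normalized Lebesgue measure, is denoted by $\|\cdot\|_{\alpha,p}$. For $p=\infty$
we write $\C^{\alpha}$ and $\|\cdot\|_{\alpha}$. The state space $E$ is the closure
of the smooth functions in $\C^{-z}$. We set
$$
\|x\|=\|x\|_{-z}, \quad |x|_*=\|x\|_{-z,2}, \quad E_R=\{x\in E\colon \|x\|\le R\}.
$$
Then $|x|_*\le\|x\|$ and $|x|_*\le C\|x\|_{H^{-z}}$, where $H^{s}$ is the Sobolev space.

Let $\chi\in C_0^{\infty}(\mathbb{R}^3)$ be radial and equal to $1$ near the
origin, and let $S_{\delta}$ be the Fourier multiplier with symbol
$\chi(\delta\,\cdot\,)$. For a cylindrical Wiener process $W$ in $H$ put
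$\xi_{\delta}=S_{\delta}\partial_tW$. Equation (\ref{e1}) is understood as the limit
of the equations
\begin{equation}\label{e-del}
\LL\Phi_{\delta}=-\Phi_{\delta}^3+(3a_{\delta}-9b_{\delta}+m)\Phi_{\delta}+\xi_{\delta},
\quad \Phi_{\delta}|_{t=0}=x,
\end{equation}
with the constants $a_{\delta}$, $b_{\delta}$ given in Section 2. By a solution of
(\ref{e-del}) we mean a mild solution for which
$t^{z/2}\|\Phi_{\delta}(t)\|_{L^{\infty}}$ is bounded on bounded intervals. It is
unique because $3z/2<1$.

The class $\FC$ consists of the functions
$G(x)=\psi(\langle x,e_1\rangle,\ldots,\langle x,e_n\rangle)$, where
$\psi\in C_b^{\infty}(\mathbb{R}^n)$ and the $e_i$ are trigonometric polynomials.
The gradient of such a function is $DG=\sum_i\partial_i\psi\,e_i$. The symbol $\nabla$ is
reserved for the gradient on $\mathbb{T}^3$.

\vskip .05in

(K1) (See \cite{H, CC, MW}, and \cite{HM, ZZ} for the Markov property.)
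Let $W$ be a cylindrical Wiener process relative to a filtration $(\mathcal{F}_t)$.
For all $x\in E$ and $T>0$ the solutions of (\ref{e-del}) converge in probability
in $C([0,T],E)$ to a process $\Phi^x$. It is Markov relative to $(\mathcal{F}_t)$,
its transition semigroup $P_t$ preserves $C_b(E)$, and
$\sup_x\mathbb{E}\|\Phi^x_1\|^r<\infty$ for every $r\ge1$.

\vskip .05in

(K2) (See \cite{ZZ}.) The semigroup $P_t$ is symmetric with respect to the
$\Phi^4_3$ measure $\mu$, a probability measure on $E$ obtained as a limit of
lattice Gibbs measures. If $(\EE,\Dom(\EE))$ is the Dirichlet form of $P_t$ in
$L^2(\mu)$, then $\FC\subset\Dom(\EE)$ and $\EE(f,G)$ equals (\ref{form}) for
$f,G\in\FC$.

\vskip .05in

No other property of $\mu$ will be used. Since the paths are continuous, (K1)
implies the strong Markov property and the strong continuity of $P_t$ in
$L^p(\mu)$ for $p<\infty$. By invariance,
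\begin{equation}\label{mom}
\int_E\|x\|^r\,d\mu<\infty \quad \hbox{for every } r\ge1.
\end{equation}

Finally, let $\Cpol$ be the class of bounded continuous functions $f$ on $E$ with
the following property. There is a continuous map $Df\colon E\to H$ such that
$\|Df(x)\|_H$ grows at most polynomially in $\|x\|$ and
$\partial_hf(x)=\langle Df(x),h\rangle$ for all $x$ and all trigonometric
polynomials $h$. Our aim is to show that $P_t$ maps bounded functions into
$\Cpol$, and to deduce that $\FC$ is dense in $\Dom(\EE)$.

\section{\sc Regularity results}

We begin with some standard estimates (see \cite{BCD, Bo, GIP} and the appendix
of \cite{MW}). For $p\in\{2,\infty\}$ and $0<t\le1$ one has
\begin{align}
\|e^{tA}f\|_{\beta,p}&\le Ct^{(\alpha-\beta)/2}\|f\|_{\alpha,p}, && \alpha\le\beta, \label{heat}\\
\|fh\|_{\alpha,p}&\le C\min\bigl\{\|f\|_{\alpha}\|h\|_{\beta,p},\ \|f\|_{\alpha,p}\|h\|_{\beta}\bigr\},
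&& \alpha<0<\alpha+\beta, \label{prod1}\\
\|fh\|_{\alpha,p}&\le C\bigl(\|f\|_{L^{\infty}}\|h\|_{\alpha,p}+\|f\|_{\alpha}\|h\|_{L^p}\bigr),
&& \alpha>0. \label{prod2}
\end{align}
In Bony's decomposition $fh=f\prec h+f\circ h+h\prec f$, the paraproduct $\prec$
is bounded from $L^{\infty}\times\C^{\beta}$ to $\C^{\beta}$, and from
$\C^{\alpha}\times\C^{\beta}$ to $\C^{\alpha+\beta}$ if $\alpha<0$. The resonant
product $\circ$ is bounded from $\C^{\alpha}\times\C^{\beta}$ to $\C^{\alpha+\beta}$
if $\alpha+\beta>0$. Moreover, for $0<\alpha<1$,
\begin{align}
\|(f\prec h)\circ k-f\,(h\circ k)\|_{\alpha+\beta+\gamma}
&\le C\|f\|_{\alpha}\|h\|_{\beta}\|k\|_{\gamma}, \quad \beta+\gamma<0<\alpha+\beta+\gamma, \label{com1}\\
\|f\prec(h\prec k)-(fh)\prec k\|_{\alpha+\gamma}
&\le C\|f\|_{\alpha}\|h\|_{\alpha}\|k\|_{\gamma}, \label{com2}\\
\|e^{tA}(f\prec h)-f\prec e^{tA}h\|_{\gamma}
&\le Ct^{(\alpha+\beta-\gamma)/2}\|f\|_{\alpha}\|h\|_{\beta}, \quad \gamma\ge\alpha+\beta, \label{com3}\\
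\|e^g-e^g\prec g\|_{2\alpha}&\le Ce^{C\|g\|_{L^{\infty}}}(1+\|g\|_{\alpha})^2, \label{com4}
\end{align}
and the map of $g$ in (\ref{com4}) is locally Lipschitz from $\C^{\alpha}$ to $\C^{2\alpha}$.

Let now $W$ be a two-sided cylindrical Wiener process on
$(\Omega,\mathcal{F},\mathbb{P})$, and let $(\mathcal{F}_t)$ be the usual augmentation
of the filtration of its past increments. Let $X_{\delta}$, $\Theta_{\delta}$,
$Y_{\delta}$ be the stationary solutions of
$$
\LL X_{\delta}=\xi_{\delta}, \quad \LL\Theta_{\delta}=X_{2,\delta}:=X_{\delta}^2-a_{\delta},
\quad \LL Y_{\delta}=X_{\delta}^3-3a_{\delta}X_{\delta},
$$
where $a_{\delta}=\mathbb{E}X_{\delta}^2$. Put
$b_{\delta}=\mathbb{E}(\Theta_{\delta}\circ X_{2,\delta})$ and, omitting the index $\delta$,
$$
\Pi_1=Y\circ X, \quad \Pi_2=\Theta\circ X_2-b, \quad \Pi_3=Y\circ X_2-3bX,
\quad \Pi_4=|\nabla\Theta|^2-b.
$$
We need one more known result.

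\vskip .05in

(K3) (See \cite{CC, MWX}, and \cite{JP} for $\Pi_4$.) As $\delta\to0$, each of
these processes converges in $L^r(\Omega,C([0,1],\C^{\alpha-\kappa}))$ for all
$r<\infty$, where $\alpha$ is given by the table
$$
\begin{array}{c|cccccccc}
 & X & X_2 & \Theta & Y & \Pi_1 & \Pi_2 & \Pi_3 & \Pi_4\\ \hline
\alpha & -1/2 & -1 & 1 & 1/2 & 0 & 0 & -1/2 & 0
\end{array}
$$
In addition, $\Theta$ and $Y$ converge in $L^r(\Omega,C^{1/8}([0,1],L^{\infty}))$.

\vskip .05in

Let $N_t$ be one plus the sum of these ten path norms of the limiting processes,
taken over $[0,t]$. The process $N$ is adapted, nondecreasing and left continuous,
and $N_1$ has moments of all orders.

The next lemma is the transformation of \cite{JP}. We include a proof because we
need the bound (\ref{Zb}) and the fact that all coefficients are adapted.

\begin{lemma}\label{lem-jp}
Let $g_{\delta}=3\Theta_{\delta}$. There are adapted processes $\Xi_{\delta}$,
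$B_{\delta}$, $Z_{0,\delta},\ldots,Z_{3,\delta}$, smooth in space, such that the
substitution $\Phi_{\delta}=\Xi_{\delta}+e^{-g_{\delta}}v$ turns equation
{\rm (\ref{e-del})}, with a bounded function $k$ added to its right-hand side, into
\begin{equation}\label{e-v}
\LL v=B_{\delta}\cdot\nabla v+\sum_{i=0}^3Z_{i,\delta}v^i+e^{g_{\delta}}k.
\end{equation}
As $\delta\to0$, the following processes converge in probability, uniformly on $[0,1]$:
$$
e^{\pm g_{\delta}} \hbox{ in } \C^{1-\kappa}, \quad B_{\delta} \hbox{ in } \C^{-\kappa}, \quad
\Xi_{\delta}, Z_{0,\delta}, Z_{1,\delta}, Z_{2,\delta} \hbox{ in } \C^{-1/2-\kappa}, \quad
Z_{3,\delta} \hbox{ in } L^{\infty}.
$$
The norms of their limits at time $t$ do not exceed
\begin{equation}\label{Zb}
CN_t^C\exp\Bigl(C\sup_{0\le s\le t}\|\Theta(s)\|_{L^{\infty}}\Bigr),
\end{equation}
where $C$ is not random.
\end{lemma}

\begin{proof}
1. We omit $\delta$ and put $\varphi=3e^gY$, $Q=YX_2-3bX$ and
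$$
\mathcal{P}(u)=-3X(u-Y)^2-(u-Y)^3+m(X-Y+u).
$$
For $u=\Phi-X+Y$ the equation reads
$$
\LL u=-(3X_2+9b)u+3Q+9bY+\mathcal{P}(u)+k.
$$
Since $(\partial_t-\Delta)g=3X_2-g$, the function $w=e^gu$ satisfies
\begin{align*}
\LL w&=e^g\LL u+(3X_2-g+|\nabla g|^2)w-2\nabla g\cdot\nabla w\\
&=-2\nabla g\cdot\nabla w+(9\Pi_4-g)w+e^g\mathcal{P}(e^{-g}w)+3e^gQ+3b\varphi+e^gk.
\end{align*}
Define $\Gamma$, $\Upsilon$ and $J$ by
$$
\LL\Upsilon=\Gamma:=3e^gQ-3b\varphi, \quad \Upsilon(0)=\varphi(0)\prec\Theta(0), \quad
J=\nabla\Theta\cdot\nabla\Upsilon-b\varphi.
$$
Then $v=w-\Upsilon$ satisfies
\begin{equation}\label{e-v2}
\LL v=-2\nabla g\cdot\nabla v+(9\Pi_4-g)(v+\Upsilon)
+e^g\mathcal{P}\bigl(e^{-g}(v+\Upsilon)\bigr)-6J+e^gk.
\end{equation}
This is (\ref{e-v}) with $\Xi=X-Y+e^{-g}\Upsilon$, $B=-2\nabla g$ and $Z_3=-e^{-2g}$.

2. Call a process admissible in $\C^{\alpha}$ if it converges in probability in
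$C([0,1],\C^{\alpha})$ and its limit obeys a bound of the form (\ref{Zb}). The
operations listed at the beginning of the section preserve admissibility.
Clearly, $e^{\pm g}$ are admissible in $\C^{1-\kappa}$ and $\varphi$ is admissible
in $\C^{1/2-\kappa}$. The analogous statement holds for $\varphi$ in the norm of
$C^{1/8}([0,t],L^{\infty})$. The products $XY$ and $XY^2$ are admissible in
$\C^{-1/2-\kappa}$. For the first one we use $\Pi_1$, and for the second one we
also use $Y^2=2Y\prec Y+Y\circ Y$ and (\ref{com1}).

We have $Q=Y\prec X_2+Q'$, where $Q'=X_2\prec Y+\Pi_3$ is admissible in
$\C^{-1/2-2\kappa}$. By (\ref{com4}) and (\ref{com1}), the process
$$
e^g\circ X_2-3be^g=(e^g-e^g\prec g)\circ X_2+\bigl[(e^g\prec g)\circ X_2-e^g(g\circ X_2)\bigr]+3e^g\Pi_2
$$
is admissible in $\C^{-\kappa}$. Next,
\begin{multline*}
\Gamma/3=e^g\prec(Y\prec X_2)+e^g\prec Q'+Q\prec e^g+e^g\circ Q'\\
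+\bigl[(Y\prec X_2)\circ e^g-Y(X_2\circ e^g)\bigr]+Y(e^g\circ X_2-3be^g).
\end{multline*}
Applying (\ref{com2}) to the first term and (\ref{com1}) to the bracket, we see that
$\Gamma'=\Gamma-\varphi\prec X_2$ is admissible in $\C^{-1/2-2\kappa}$.

3. Let $\Upsilon'=\Upsilon-\varphi\prec\Theta$, and denote by $T_t(f,h)$ the difference
estimated in (\ref{com3}). Duhamel's formula for $\Upsilon$ and $\Theta$ gives
\begin{multline*}
\Upsilon'(t)=T_t(\varphi(0),\Theta(0))+(\varphi(0)-\varphi(t))\prec e^{tA}\Theta(0)\\
+\int_0^t\Bigl[T_{t-s}(\varphi(s),X_2(s))+(\varphi(s)-\varphi(t))\prec e^{(t-s)A}X_2(s)
+e^{(t-s)A}\Gamma'(s)\Bigr]\,ds.
\end{multline*}
We estimate this in $\C^{1+2\kappa}$. The first term is bounded even in
$\C^{3/2-2\kappa}$, and the second carries the factor $t^{1/8-3\kappa/2}$. The three
terms under the integral carry the integrable factors
$$
(t-s)^{-3/4-2\kappa}, \quad (t-s)^{-7/8-3\kappa/2}, \quad (t-s)^{-3/4-2\kappa}.
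$$
Hence $\Upsilon'$ is admissible in $\C^{1+2\kappa}$ and $\Upsilon$ is admissible in
$\C^{1-\kappa}$. With summation over the components of the gradients,
\begin{multline*}
J=\nabla\Theta\prec\nabla\Upsilon+\nabla\Upsilon\prec\nabla\Theta
+\nabla\Theta\circ(\nabla\Upsilon'+\nabla\varphi\prec\Theta)\\
+\bigl[(\varphi\prec\nabla\Theta)\circ\nabla\Theta-\varphi\,(\nabla\Theta\circ\nabla\Theta)\bigr]
+\varphi\,(\Pi_4-2\nabla\Theta\prec\nabla\Theta),
\end{multline*}
so $J$ is admissible in $\C^{-2\kappa}$. By (\ref{e-v2}), each of $Z_0$, $Z_1$, $Z_2$
is a finite sum of terms in which one of
$1$, $Y$, $Y^2$, $Y^3$, $X$, $XY$, $XY^2$, $\Pi_4$, $J$ is multiplied by a polynomial in
$g$, $e^{\pm g}$, $\Upsilon$. It remains to apply (\ref{prod1}).
\end{proof}

For $0<\tau\le1$ and $p\in\{2,\infty\}$ set
$$
\tn{v}_p=\sup_{0\le t\le\tau}\|v(t)\|_{-z,p}+\sup_{0<t\le\tau}t^{(1+2\kappa+z)/2}\|v(t)\|_{1+2\kappa,p}.
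$$
Let $\mathcal{X}$ be the Banach space of paths on $[0,\tau]$ that are continuous in
the sense of distributions and have $\tn{v}_{\infty}<\infty$. Note that
$\tn{v}_2\le\tn{v}_{\infty}$. Write $If(t)=\int_0^te^{(t-s)A}f(s)\,ds$ and, for given
coefficients $B$, $Z_i$, put
\begin{align*}
\mathcal{N}(v)&=I\bigl[B\cdot\nabla v+Z_0+Z_1v+Z_2v^2+Z_3v^3\bigr],\\
\KK_{v,w}\eta&=I\bigl[B\cdot\nabla\eta+Z_1\eta+Z_2(v+w)\eta+Z_3(v^2+vw+w^2)\eta\bigr].
\end{align*}
Thus $\mathcal{N}(w)-\mathcal{N}(v)=\KK_{v,w}(w-v)$.

\begin{lemma}\label{lem-det}
Suppose that $B$, $Z_1$, $Z_2$, $Z_3$ are bounded by $M$ on $[0,\tau]$ in the norms of
Lemma~{\rm\ref{lem-jp}}. Let $\rho\ge1$ and let $v$, $w$, $w'$ lie in the ball of
radius $\rho$ in $\mathcal{X}$. Then for $\eta\in\mathcal{X}$ and $p\in\{2,\infty\}$
\begin{align*}
\tn{\KK_{v,w}\eta}_p&\le C\tau^{1/10}M\rho^2\,\tn{\eta}_p,\\
\tn{(\KK_{v,w}-\KK_{v,w'})\eta}_p&\le C\tau^{1/10}M\rho\,\tn{w-w'}_{\infty}\tn{\eta}_p.
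\end{align*}
\end{lemma}

\begin{proof}
By interpolation,
$$
\|\eta(t)\|_{L^p}\le Ct^{-0.3}\tn{\eta}_p, \quad
\|\eta(t)\|_{1/2+2\kappa,p}\le Ct^{-0.56}\tn{\eta}_p, \quad
\|\nabla\eta(t)\|_{2\kappa,p}\le Ct^{-0.81}\tn{\eta}_p.
$$
Hence (\ref{prod1}) and (\ref{prod2}) give, for any $v,w\in\mathcal{X}$ and at time $t$,
\begin{gather*}
\|B\cdot\nabla\eta\|_{-\kappa,p}\le CMt^{-0.81}\tn{\eta}_p, \quad
\|Z_1\eta\|_{-1/2-\kappa,p}\le CMt^{-0.56}\tn{\eta}_p,\\
\|Z_2\,v\eta\|_{-1/2-\kappa,p}\le CMt^{-0.86}\tn{v}_{\infty}\tn{\eta}_p, \quad
\|Z_3\,vw\eta\|_{L^p}\le CMt^{-0.9}\tn{v}_{\infty}\tn{w}_{\infty}\tn{\eta}_p.
\end{gather*}
Each norm on the left dominates $\|\cdot\|_{-z,p}$ up to a constant. Since
$\int_0^t(t-s)^{-0.81}s^{-0.9}\,ds=Ct^{0.1-0.81}$, estimate (\ref{heat}) yields
$\tn{If}_p\le C\tau^{1/10}\sup_tt^{0.9}\|f(t)\|_{-z,p}$. Both assertions follow.
\end{proof}

The following proposition is the local part of the argument. It couples two
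solutions starting in $E_R$, except on an event of small probability, and it
keeps control of their distance on that event as well.

\begin{proposition}\label{pr-loc}
There exist numbers $q\ge2$, $R_0\ge2$ and a probability measure $\mathbf{P}$, under
which $(W_t-W_0)_{t\ge0}$ is a cylindrical Wiener process relative to $(\mathcal{F}_t)$,
with the following properties. For every $R\ge R_0$ there are a number
$\tau\in(0,R^{-8}]$ and a stopping time $\sigma\le\tau$ such that
\begin{equation}\label{loss}
\mathbf{P}(\sigma<\tau)\le C_rR^{-r} \quad \hbox{for every } r\ge1,
\end{equation}
with $C_r$ independent of $R$. For all $x,y\in E_R$ there are a progressively
measurable $H$-valued process $k=k^{x,y}$ on $[0,\tau]$ and a random element
$\Psi=\Psi^{x,y}$ of $E$ such that:

{\rm (i)} almost surely $\|k\|_{L^2([0,\tau],H)}\le R^q|x-y|_*$, and if $x\pm h\in E_R$, then
$$
\|k^{x,x+h}+k^{x,x-h}\|_{L^2([0,\tau],H)}\le R^q\|h\|^2;
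$$

{\rm (ii)} almost surely $\Phi^x_{\sigma}$ and $\Psi$ belong to $E_{R^q}$,
$|\Psi-\Phi^x_{\sigma}|_*\le R^q|x-y|_*$, and $\Psi=\Phi^x_{\sigma}$ on $\{\sigma=\tau\}$;

{\rm (iii)} for every bounded Borel function $F$ and every $t\ge\tau$
$$
P_tF(y)=\mathbf{E}\bigl[\varrho\,P_{t-\sigma}F(\Psi)\bigr], \quad
\varrho=\exp\Bigl(-\int_0^{\tau}\langle k,dW\rangle-\frac12\int_0^{\tau}\|k\|_H^2\,ds\Bigr).
$$
\end{proposition}

\begin{proof}
1. Localization. Choose $K$ with $\mathbb{P}(N_0\le K)\ge1/2$, and let $\mathbf{P}$ be
$\mathbb{P}$ conditioned on this event. The event belongs to $\mathcal{F}_0$, so $W$
remains a Wiener process at positive times. For $R\ge R_0:=\max\{K,2\}$ put
$\sigma'=\inf\{t\ge0\colon N_t>R\}\wedge R^{-8}$. By left continuity,
$N_{\sigma'}\le R$. Hence
$$
\|\Theta(t)\|_{L^{\infty}}\le CK+Rt^{1/8}\le CK+1 \quad \hbox{for } t\le\sigma',
$$
and on $[0,\sigma']$ the quantity (\ref{Zb}) is at most a fixed power of $R$.

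From now on all the processes of Lemma \ref{lem-jp}, for $\delta>0$ and in the limit,
are stopped at $\sigma'$. Symbols without $\delta$ denote the limits. Put
$v_0^x=e^{g(0)}(x-\Xi(0))$. By (\ref{heat}) and (\ref{prod1}) there is $q_0\ge1$,
independent of $R$, such that $M=R^{q_0}$ bounds the norms of all these limits and
\begin{equation}\label{M}
\tn{IZ_0}_{\infty}\le M, \quad \tn{e^{tA}v_0^x}_{\infty}\le M, \quad
\tn{e^{tA}(v_0^y-v_0^x)}_p\le M\|x-y\|_{-z,p}
\end{equation}
for $x,y\in E_R$, $p\in\{2,\infty\}$ and any $\tau\le1$.

Take $\tau=cM^{-30}$ with a small constant $c\le1$. By Lemma \ref{lem-det}, we can
choose $c$ so that
\begin{equation}\label{contr}
\tn{\KK_{v,w}\eta}_p\le\frac14\tn{\eta}_p, \quad
\tn{(\KK_{v,w}-\KK_{v,w'})\eta}_p\le\frac{1}{16M}\tn{w-w'}_{\infty}\tn{\eta}_p
\end{equation}
whenever the coefficients are bounded by $2M$ and $v,w,w'$ lie in the ball of radius
$10M$. Set $\sigma=\sigma'\wedge\tau$. Since $\tau\le R^{-8}$, we have
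$\{\sigma<\tau\}\subset\{N_1>R\}$, which gives (\ref{loss}).

2. Construction of the coupling. By (\ref{M}) and (\ref{contr}), the map
$v\mapsto e^{tA}v_0^x+\mathcal{N}(v)$ is a contraction of the ball of radius $4M$ in
$\mathcal{X}$. Let $v$ be its fixed point. Put $\ell(t)=\min\{1,2-2t/\tau\}$ and
consider the equation
\begin{equation}\label{e-eta}
\eta=e^{tA}(v_0^y-v_0^x)+\KK_{v,v+\ell\eta}\,\eta.
\end{equation}
Its right-hand side maps the same ball into itself with Lipschitz constant at most
$1/4+4M/(16M)=1/2$. So (\ref{e-eta}) has a solution in this ball. Both $v$ and $\eta$
are adapted, being limits of Picard iterations. From (\ref{M}) and (\ref{contr}) we get
\begin{equation}\label{eta}
\tn{\eta}_p\le2M\|x-y\|_{-z,p}, \quad p\in\{2,\infty\}.
\end{equation}
Let $w=v+\ell\eta$, so that $\tn{w}_{\infty}\le8M$. The function $\ell$ depends only on
time and $\ell(0)=1$, hence
$\ell\eta=e^{tA}(v_0^y-v_0^x)+\KK_{v,w}(\ell\eta)+I(\ell'\eta)$. Adding the equation
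for $v$, we obtain
\begin{equation}\label{e-w}
w=e^{tA}v_0^y+\mathcal{N}(w)+I(e^gk), \quad \hbox{where } k:=\ell'e^{-g}\eta.
\end{equation}
The process $k$ vanishes for $t<\tau/2$ and is bounded in $\C^{1-\kappa}$. Moreover,
\begin{equation}\label{k}
\|k(t)\|_H\le CM\tau^{-1-z/2}\tn{\eta}_2.
\end{equation}
Together with (\ref{eta}) this gives the first inequality in (i) for large $q$.

Let $\eta^{\pm}$ and $w^{\pm}$ correspond to $y=x\pm h$. The initial values of
$\eta^{\pm}$ are opposite, so
$$
\eta^++\eta^-=\KK_{v,w^+}(\eta^++\eta^-)+(\KK_{v,w^-}-\KK_{v,w^+})\eta^-.
$$
Now (\ref{contr}) and (\ref{eta}) yield $\tn{\eta^++\eta^-}_{\infty}\le M\|h\|^2$. Since $k$
is linear in $\eta$, the second inequality in (i) follows as in (\ref{k}).

3. Identification. By Girsanov's theorem,
$\widetilde W_t=W_t-W_0+\int_0^{t\wedge\tau}k\,ds$ is a cylindrical Wiener process relative
to $(\mathcal{F}_t)$ under the equivalent measure $\varrho\,\mathbf{P}$. Let
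$\widetilde\Phi_{\delta}$ and $\widetilde\Phi$ be the processes from (K1) driven by
$\widetilde W$ and starting from $y$. We claim that almost surely
\begin{equation}\label{ident}
\widetilde\Phi=\Xi+e^{-g}w \quad \hbox{on } [0,\sigma].
\end{equation}
Pass to a sequence $\delta\to0$ along which $\widetilde\Phi_{\delta}$ and the processes of
Lemma \ref{lem-jp} converge almost surely, and fix a sample point at which they do.
Define $v^y_{0,\delta}$ and $\mathcal{N}_{\delta}$ by means of the approximating
coefficients and set
$$
\mathcal{M}_{\delta}(u)=e^{tA}v^y_{0,\delta}+\mathcal{N}_{\delta}(u)+I(e^{g_{\delta}}S_{\delta}k).
$$
For small $\delta$, by (\ref{contr}), this map has Lipschitz constant $1/4$ on the ball
of radius $10M$. The operator $\mathcal{N}$ is linear in its coefficients, and
$S_{\delta}k\to k$ uniformly. Therefore Lemma \ref{lem-det} and (\ref{e-w}) show that
$\mathcal{M}_{\delta}(w)\to w$ in $\mathcal{X}$. It follows that for small $\delta$ the map
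$\mathcal{M}_{\delta}$ has a fixed point $w_{\delta}$ with $w_{\delta}\to w$ in $\mathcal{X}$.

By Lemma \ref{lem-jp}, on $[0,\sigma]$ the function $\Xi_{\delta}+e^{-g_{\delta}}w_{\delta}$
satisfies (\ref{e-del}) with initial value $y$ and noise
$\xi_{\delta}+S_{\delta}k=S_{\delta}\partial_t\widetilde W$. Its uniform norm is
$O(t^{-z/2})$, so it coincides with $\widetilde\Phi_{\delta}$. In the limit we obtain
(\ref{ident}).

For $y=x$ we have $\eta=0$ and $k=0$, so (\ref{ident}) also shows that
$\Phi^x=\Xi+e^{-g}v$ on $[0,\sigma]$. Put $\Psi=\widetilde\Phi_{\sigma}$. Then
$$
\Psi-\Phi^x_{\sigma}=\ell(\sigma)e^{-g(\sigma)}\eta(\sigma).
$$
As $\ell(\tau)=0$, assertion (ii) follows for large $q$ from (\ref{prod1}), (\ref{eta})
and the bounds on $v$ and $w$. Assertion (iii) is the strong Markov property of
$\widetilde\Phi$ under $\varrho\,\mathbf{P}$.
\end{proof}

We now account for the mass lost on the event $\{\sigma<\tau\}$.

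\begin{theorem}\label{th-lip}
There are numbers $C$ and $q$ such that for all $t>0$, all $x,y\in E$ and every Borel
function $F$ with $|F|\le1$
$$
|P_tF(x)-P_tF(y)|\le C\bigl(1+t^{-1}+\|x\|+\|y\|\bigr)^q\,|x-y|_*.
$$
\end{theorem}

\begin{proof}
For $\varepsilon>0$ put
$$
\Lambda_{\varepsilon}(R)=\sup\Bigl\{\frac{|P_tF(x)-P_tF(y)|}{|x-y|_*+\varepsilon}\colon\
|F|\le1,\ t\ge R^{-1},\ x,y\in E_R\Bigr\}\le\frac{2}{\varepsilon}.
$$
Let $R\ge R_0$ and let $F$, $t$, $x$, $y$ be as in this supremum. By the strong Markov
property, $P_tF(x)=\mathbf{E}P_{t-\sigma}F(\Phi^x_{\sigma})$. Hence Proposition
\ref{pr-loc} gives
$$
|P_tF(y)-P_tF(x)|\le\mathbf{E}|\varrho-1|
+\mathbf{E}\bigl[|P_{t-\sigma}F(\Psi)-P_{t-\sigma}F(\Phi^x_{\sigma})|;\ \sigma<\tau\bigr].
$$
By Pinsker's inequality,
$$
\mathbf{E}|\varrho-1|\le(-2\,\mathbf{E}\log\varrho)^{1/2}
=\Bigl(\mathbf{E}\int_0^{\tau}\|k\|_H^2\,ds\Bigr)^{1/2}\le R^q|x-y|_*.
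$$
In the second term both points belong to $E_{R^q}$, their distance is at most
$R^q|x-y|_*$, and $t-\sigma\ge R^{-1}-R^{-8}\ge R^{-q}$. Consequently,
\begin{equation}\label{rec}
\Lambda_{\varepsilon}(R)\le R^q+\pi(R)\Lambda_{\varepsilon}(R^q),
\quad \hbox{where } \pi(R)=R^q\,\mathbf{P}(\sigma<\tau).
\end{equation}
The function $V(R)=R^q$ is a Lyapunov function for this recursion. Indeed, by
(\ref{loss}) with $r=q^2+1$ there is $R_1\ge R_0$ such that
$$
\pi(R)V(R^q)\le V(R)/2 \quad \hbox{for all } R\ge R_1.
$$
The number $\theta=\sup_{R\ge R_1}\Lambda_{\varepsilon}(R)/V(R)$ is finite, and
(\ref{rec}) shows that $\theta\le1+\theta/2$. Thus $\Lambda_{\varepsilon}(R)\le2R^q$ for
$R\ge R_1$. Since $R_1$ does not depend on $\varepsilon$, it remains to let
$\varepsilon\to0$ and take $R=\max\{R_1,t^{-1},\|x\|,\|y\|\}$.
\end{proof}

\begin{theorem}\label{th-c1}
For every $t>0$ and every bounded Borel function $F$, the function $f=P_tF$ is
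Fr\'echet differentiable on $E$ and belongs to $\Cpol$.
\end{theorem}

\begin{proof}
1. We may assume that $|F|\le1$. Let us prove that for $x$ in a fixed ball and all
sufficiently small $h\in E$
\begin{equation}\label{second}
|f(x+h)+f(x-h)-2f(x)|\le C\|h\|^{3/2}.
\end{equation}
Let $q$ be as in Proposition \ref{pr-loc}. Put $R=\|h\|^{-1/(4q)}$ and
$\varepsilon=R^q\|h\|=\|h\|^{3/4}$. For small $h\ne0$ we have $R\ge R_0$, $\varepsilon\le1$,
$t\ge\tau$ and $x\pm h\in E_R$. Mark the objects corresponding to $y=x\pm h$ by
$\pm$, and let $\varrho^{\pm}_s$ be the exponential martingales with terminal values
$\varrho^{\pm}$. Then $\mathbf{E}(\varrho^{\pm})^2\le e^{\varepsilon^2}$ and
$$
\varrho^{\pm}-1+\int_0^{\tau}\langle k^{\pm},dW\rangle
=-\int_0^{\tau}(\varrho_s^{\pm}-1)\langle k^{\pm},dW\rangle.
$$
By Doob's inequality, the $L^2$-norm of the right-hand side is at most
$2\varepsilon(e^{\varepsilon^2}-1)^{1/2}\le3\varepsilon^2$. The norm of $k^++k^-$ is at
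most $R^q\|h\|^2\le\varepsilon^2$, so
$\mathbf{E}|\varrho^++\varrho^--2|\le7\varepsilon^2$. With $U=P_{t-\sigma}F$, the second
difference in (\ref{second}) equals
$$
\mathbf{E}\bigl[(\varrho^++\varrho^--2)U(\Phi^x_{\sigma})\bigr]
+\sum_{\pm}\mathbf{E}\bigl[\varrho^{\pm}\bigl(U(\Psi^{\pm})-U(\Phi^x_{\sigma})\bigr);\ \sigma<\tau\bigr].
$$
Its absolute value is at most $7\varepsilon^2+4e^{1/2}\mathbf{P}(\sigma<\tau)^{1/2}$. Now
(\ref{loss}) with $r=12q$ gives (\ref{second}).

2. Put $d_n(x,h)=2^n(f(x+2^{-n}h)-f(x))$. By (\ref{second}),
$|d_{n+1}-d_n|\le C2^{-n/2}\|h\|^{3/2}$ as soon as $2^{-n}\|h\|$ is small. Hence for
every $h$ the functions $d_n(\,\cdot\,,h)$ converge uniformly on balls to a continuous
function $d(\,\cdot\,,h)$, and for small $h$
$$
|f(x+h)-f(x)-d(x,h)|\le C\|h\|^{3/2}.
$$
Clearly, $d(x,2h)=2d(x,h)$. Applying (\ref{second}) to the segment with endpoints
$x+2^{-n}h$ and $x+2^{-n}h'$, we obtain $d(x,h)+d(x,h')=d(x,h+h')$. By Theorem
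\ref{th-lip},
$$
|d(x,h)|\le C(1+\|x\|)^q|h|_*,
$$
where $C$ depends on $t$. So $d(x,\,\cdot\,)$ is a continuous linear functional, and it
is the Fr\'echet derivative of $f$. By the same bound, on smooth functions it is given
by an element $Df(x)\in H^{z}$ of norm at most $C(1+\|x\|)^q$. The Fourier coefficients
of $Df(x)$ are continuous in $x$, and $H^z$ is compactly embedded in $H$. Therefore
$Df\colon E\to H$ is continuous.
\end{proof}

\section{\sc Uniqueness results}

Denote by $\mathcal{H}_0$ the closure of $\FC$ in the Hilbert space $\Dom(\EE)$ with
norm $(\EE(f,f)+\|f\|^2_{L^2(\mu)})^{1/2}$. By (K2), the gradient extends to a continuous
map $D\colon\mathcal{H}_0\to L^2(\mu,H)$, and $(\EE,\mathcal{H}_0)$ is the closure of the
form (\ref{form}).

\begin{lemma}\label{lem-appr}
Every $f\in\Cpol$ belongs to $\mathcal{H}_0$, and its gradient as an element of
$\mathcal{H}_0$ coincides with its classical gradient $Df$.
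\end{lemma}

\begin{proof}
The operators $S_{\delta}$ are uniformly bounded on $E$ and on $H$, and converge strongly
to the identity on both spaces. The function $f_{\delta}=f\circ S_{\delta}$ is a bounded
$C^1$ function of finitely many Fourier coefficients, with
$Df_{\delta}(x)=S_{\delta}Df(S_{\delta}x)$. Thus $f_{\delta}\to f$ and $Df_{\delta}\to Df$
pointwise, and the gradients are dominated by one polynomial in $\|x\|$. By
(\ref{mom}), the convergence holds in $L^2(\mu)$ and $L^2(\mu,H)$, respectively.

For fixed $\delta$, convolve $f_{\delta}$ in these finitely many variables with a smooth
compactly supported approximate identity. This gives functions of class $\FC$. They
converge to $f_{\delta}$ together with their gradients, again pointwise and with a
polynomial majorant. Hence there are $G_n\in\FC$ with $G_n\to f$ in $L^2(\mu)$ and
$DG_n\to Df$ in $L^2(\mu,H)$. By (K2), this is a Cauchy sequence in $\Dom(\EE)$.
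\end{proof}

We can now answer the question of \cite{ZZ}.

\begin{theorem}\label{th-core}
The class $\FC$ is dense in $\Dom(\EE)$. In other words, the Dirichlet form of the
dynamical $\Phi^4_3$ model is the closure of the form {\rm (\ref{form})}. The diffusion
associated with this closure has the same law as the pathwise solution of
{\rm (\ref{e1})} for $\mu$-almost every starting point.
\end{theorem}

\begin{proof}
By Theorem \ref{th-c1} and Lemma \ref{lem-appr}, $P_tF\in\mathcal{H}_0$ for every bounded
$F$ and every $t>0$. By the spectral theorem, $P_t$ is bounded from $L^2(\mu)$ to
$\Dom(\EE)$. Since $\mathcal{H}_0$ is closed, $P_tu\in\mathcal{H}_0$ for all
$u\in L^2(\mu)$. If $u\in\Dom(\EE)$, then $P_tu\to u$ in $\Dom(\EE)$ as $t\to0$, so
$u\in\mathcal{H}_0$.

The two processes therefore have the same semigroup in $L^2(\mu)$. As $E$ is separable,
their finite-dimensional distributions at rational times agree for $\mu$-almost every
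starting point. Their paths are continuous, so their laws agree.
\end{proof}

Next we consider the generator. Let $\mathcal{D}$ be the set of all $f\in\Cpol$ for which
there is a function $Lf\in C_b(E)$ such that
\begin{equation}\label{ibp}
\frac12\int_E\langle Df,DG\rangle\,d\mu=-\int_EG\,Lf\,d\mu \quad \hbox{for all } G\in\FC.
\end{equation}
Thus $2Lf$ is the divergence of $Df$ with respect to $\mu$. It is uniquely determined on
the topological support $\Sigma$ of $\mu$. The definition of $(L,\mathcal{D})$ involves
only the measure $\mu$ and makes no reference to equation (\ref{e1}).

By a solution of the Cauchy problem
\begin{equation}\label{fpk}
\partial_t\nu_t=L^*\nu_t, \quad \nu_0=\nu,
\end{equation}
we mean a measurable family $(\nu_t)_{t\ge0}$ of signed measures on $\Sigma$, bounded in
variation, such that
$$
\int f\,d\nu_t=\int f\,d\nu+\int_0^t\int Lf\,d\nu_s\,ds
\quad \hbox{for all } f\in\mathcal{D},\ t\ge0.
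$$

\begin{theorem}\label{th-op}
{\rm (i)} For every $p\in[1,\infty)$, the closure of $(L,\mathcal{D})$ in $L^p(\mu)$ is the
generator of $P_t$. In particular, $(L,\mathcal{D})$ is essentially self-adjoint, and
$P_t$ is the only strongly continuous semigroup in $L^p(\mu)$ whose generator extends it.

{\rm (ii)} For every finite signed measure $\nu$ on $\Sigma$, problem {\rm (\ref{fpk})}
has exactly one solution, namely $\nu_t=\int P_t(x,\,\cdot\,)\,\nu(dx)$.
\end{theorem}

\begin{proof}
Let $L_p$ be the generator of $P_t$ in $L^p(\mu)$, and let $f\in\mathcal{D}$. By Lemma
\ref{lem-appr} and Theorem \ref{th-core}, identity (\ref{ibp}) extends to
$\EE(f,G)=-\int G\,Lf\,d\mu$ for all $G\in\Dom(\EE)$. Hence $f\in\Dom(L_2)$ and
\begin{equation}\label{dyn}
P_tf=f+\int_0^tP_sLf\,ds
\end{equation}
$\mu$-almost everywhere. Since $f$ and $Lf$ are bounded, $L\subset L_p$ for every $p$.

For $F\in C_b(E)$ and $\alpha,\varepsilon>0$ put
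$$
f_{\alpha,\varepsilon}=P_{\varepsilon}\int_0^{\infty}e^{-\alpha s}P_sF\,ds.
$$
This function belongs to $\Cpol$ by Theorem \ref{th-c1}, and
$L_2f_{\alpha,\varepsilon}=\alpha f_{\alpha,\varepsilon}-P_{\varepsilon}F\in C_b(E)$. By Lemma
\ref{lem-appr}, it satisfies (\ref{ibp}). Thus
\begin{equation}\label{range}
f_{\alpha,\varepsilon}\in\mathcal{D}, \quad (\alpha-L)f_{\alpha,\varepsilon}=P_{\varepsilon}F.
\end{equation}
It follows that $(\alpha-L)\mathcal{D}$ is dense in $L^p(\mu)$, so $\mathcal{D}$ is a core
for $L_p$. A generator cannot properly extend another generator, and (i) is proved.

The continuous function $P_t(\,\cdot\,,\Sigma)$ equals $1$ almost everywhere, hence
everywhere on $\Sigma$. For the same reason (\ref{dyn}) holds everywhere on $\Sigma$.
This gives the existence in (ii). Now let $(\nu_t)$ be a solution with $\nu=0$. Taking
the Laplace transform of the equation and using (\ref{range}), we find
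$$
\int_0^{\infty}e^{-\alpha t}\int P_{\varepsilon}F\,d\nu_t\,dt=0.
$$
Let $\varepsilon\to0$. As $\alpha$ is arbitrary, for each $F\in C_b(E)$ we have
$\int F\,d\nu_t=0$ for almost all $t$. With $F=Lf$ the equation now shows that
$\int f\,d\nu_t=0$ for all $t$ and all $f\in\mathcal{D}$. Finally,
$\alpha f_{\alpha,1/\alpha}\to F$ boundedly and pointwise as $\alpha\to\infty$, whence
$\nu_t=0$ for all $t$.
\end{proof}

The same results provide a large family of continuous vector fields along which one can
integrate by parts with respect to $\mu$. They also show that the corresponding weak
Sobolev space coincides with the strong one. For $f\in\mathcal{D}$ and $G\in\FC$ put
\begin{equation}\label{fields}
U=G\,Df, \quad {\rm div}_{\mu}U=2G\,Lf+\langle DG,Df\rangle.
\end{equation}

\begin{proposition}\label{pr-ws}
The fields {\rm (\ref{fields})} span a dense subspace of $L^2(\mu,H)$. For
$u\in L^2(\mu)$ and $w\in L^2(\mu,H)$, the identity
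\begin{equation}\label{weak}
\int_Eu\,{\rm div}_{\mu}U\,d\mu=-\int_E\langle w,U\rangle\,d\mu
\end{equation}
holds for all these fields if and only if $u\in\mathcal{H}_0$ and $Du=w$.
\end{proposition}

\begin{proof}
By Theorem \ref{th-op}, $\mathcal{D}$ is dense in $\mathcal{H}_0$. So the closed span of
the fields contains $G\,DG'$ for all $G,G'\in\FC$. For a trigonometric polynomial $e$ we
have
$$
e=\cos\langle x,e\rangle\,D\sin\langle x,e\rangle-\sin\langle x,e\rangle\,D\cos\langle x,e\rangle.
$$
Hence the closed span contains all fields $Ge$, and so it is the whole space.

If $u\in\FC$ and $w=Du$, then (\ref{weak}) is (\ref{ibp}) with test function $uG$. By
continuity it holds for all $u\in\mathcal{H}_0$. Conversely, (\ref{weak}) with $G=1$ gives
$|\int u\,Lf\,d\mu|\le C\EE(f,f)^{1/2}$ for $f\in\mathcal{D}$. This extends to $\Dom(L_2)$,
since $\mathcal{D}$ is a core. For $f=P_{2t}u$ we obtain
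$$
\EE(P_tu,P_tu)\le C\EE(P_{2t}u,P_{2t}u)^{1/2}\le C\EE(P_tu,P_tu)^{1/2}.
$$
Thus $\EE(P_tu,P_tu)\le C^2$ for all $t>0$, and $u\in\Dom(\EE)=\mathcal{H}_0$. The equality
$Du=w$ follows from the density of the fields.
\end{proof}

\begin{remark}\rm
We do not assert that cylinder functions belong to the domain of the generator. They
are a core for the form, while $\mathcal{D}$ is a core for the operator. Our constants
depend on the torus, and the equation on $\mathbb{R}^3$ is not covered.
\end{remark}

We end with an example showing that H\"older continuity of the transition probabilities
could not replace Theorem \ref{th-lip}. Forms of this type are studied in \cite{LY}.

\begin{example}\label{ex}\rm
Let $\mathfrak{C}\subset[0,1]$ be the Cantor set, let $c$ be the Cantor function, and put
$s(x)=x+c(x)$. In $L^2([0,1])$ consider the Dirichlet form
$$
\EE'(u\circ s,u\circ s)=\frac12\int_0^2|u'(r)|^2\,dr, \quad u\in W^{1,2}(0,2),
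$$
which corresponds to the reflecting diffusion with scale function $s$. The set
$s(\mathfrak{C})$ has measure $1$. The derivative of $s^{-1}$ vanishes almost everywhere
on this set and equals $1$ outside it. Hence every smooth function $f$ belongs to the
domain, and $\EE'(f,f)=\frac12\int_0^1|f'|^2\,dx$. So the analogue of (K2) holds.

The domain of $\EE'$ is continuously embedded in a H\"older space, and at positive times
the semigroup maps $L^2$ continuously into the domain. Therefore the transition
probabilities are H\"older continuous in total variation. Nevertheless, $c$ belongs to
the domain and $\EE'(c-f,c-f)\ge1/2$ for every smooth $f$. Thus smooth functions are not
dense, and the diffusion differs from the reflecting Brownian motion.
\end{example}

\end{document}
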